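\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\W}{\mathbb W}
\newcommand{\cB}{\mathcal B}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\dd}{\mathrm d}
\newcommand{\ee}{\mathrm e}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\Var}{Var}

\title{Gibbs measures of nonlinear Schr\"odinger equations as limits of three-dimensional Bose gases with repulsion $|x|^{-s}$, for all $s<3$}
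\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We derive the Gibbs measure of the nonlinear Schr\"odinger equation on the three-dimensional torus from the grand canonical state of a Bose gas, for interaction potentials of positive type comparable to $|x|^{-s}$, in the whole integrable range $0<s<3$. Neither the state nor the potential is regularized, and all correlation functions converge in $L^q$ for $q<3$. The range includes $s\ge 5/2$, where the renormalized classical interaction has infinite variance. Our chemical potential contains a nonperturbative two-body correction to Wick ordering, which diverges for $s>8/3$. The proof adds the Brownian loops of the gas in order of decreasing duration, and controls the resulting flow by a self-improving convexity estimate.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

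The Gibbs measure of a nonlinear Schr\"odinger equation on $\Lambda=\R^3/\mathbb Z^3$ is formally proportional to
\begin{equation}\label{formal}
\exp\Big(-\int\big(|\nabla\phi|^2+\kappa|\phi|^2\big)-\frac12\iint|\phi(x)|^2\,w(x-y)\,|\phi(y)|^2\Big)\,\dd\phi .
\end{equation}
The derivation of such measures from many-body quantum mechanics was begun by Lewin, Nam, and Rougerie \cite{LNR15}. Fr\"ohlich, Knowles, Schlein, and Sohinger \cite{FKSS17} obtained the first result for renormalized measures in two and three dimensions. Their main theorem gives Hilbert--Schmidt convergence of all correlation functions of a modified grand canonical state, for bounded $w$ of positive type. Sohinger \cite{Soh} extended it to $w\in L^p$, with $p>3$ in three dimensions. The modification of the state was removed in \cite{LNR21,FKSS22}, for bounded potentials with some regularity. Nam, Zhu, and Zhu \cite{NZZ26} treated the true state with an unbounded potential in two dimensions, for Bessel potentials of order in $(3/2,2]$. Local field theories have been derived from bounded potentials of shrinking range; see \cite{FKSS25,NZZ25,Liang}. In those works the range stays much larger than the thermal wavelength.

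The classical theory allows far stronger singularities. For $w\asymp|x|^{-s}$, Bringmann \cite{Bri} and Oh, Okamoto, and Tolomeo \cite{OOT} constructed measures of the type \eqref{formal} for all $s<3$. There is a threshold at $s=5/2$, from which on the renormalized interaction has infinite variance and their measures are singular with respect to the free field. A perturbative expansion of the partition function then diverges at second order, and there is no bound on the relative entropy.

In this paper we prove the convergence of the true grand canonical state for all $s<3$. This includes the Coulomb singularity and the range $5/2\le s<3$. For $s\ge3$ the interaction in \eqref{formal} is infinite for every smooth $\phi\ne0$. For $s>2$ the quantum problem has a feature with no classical counterpart: far below the thermal wavelength, the potential acts like a hard core. For $s\ge 8/3$ this effect is visible in the chemical potential.

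\paragraph{Conventions.}
We write $|x|$ for the distance from $x\in\Lambda$ to $0$, $\psi_t$ for the kernel of $\ee^{t\Delta}$ on $\Lambda$, $\hat w(0)=\int w$, and $\N^*=\{1,2,\dots\}$. The mass of a measure $n$ is $|n|$. Brownian motion has generator $\Delta$ unless stated otherwise. Constants $C,c>0$ may depend on the parameters $r,\bar s,C_0$ below and on a bound for $|\kappa|$. The parameter $\nu$ is always small, and $O(\nu^\infty)$ means $O(\nu^k)$ for every $k$.

\subsection{The classical system and Gibbs measures}

Fix $2<\bar s<3$, $2\bar s-4<r<2$, and $C_0\ge1$. An even measurable function $w$ is \emph{admissible} if, for some $\epsilon_w\in[0,1]$,
\begin{equation}\label{adm}
C_0^{-1}\av{x}^{-r}\le w(x)\le C_0\av{x}^{-\bar s},\qquad \av{x}:=|x|+\epsilon_w .
\end{equation}
Every even $w\asymp|x|^{-s}$ with $0<s<3$ is admissible with $\epsilon_w=0$. Indeed, take $\bar s=s$ if $s>2$, and $r=s/2$, $\bar s=2+r/4$ otherwise. Examples of positive type are the Bessel potentials $\hat w(k)=(1+|k|^2)^{-(3-s)/2}$. We often use the elementary estimate
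\begin{equation}\label{gauss}
\psi_t*\av{\cdot}^{-\chi}\asymp(\av{\cdot}+\sqrt t)^{-\chi}\qquad(0<\chi<3,\ 0<t\le C).
\end{equation}
It shows that the potentials $w^\epsilon:=w*\psi_{\epsilon^2}$, $0<\epsilon\le1$, are admissible with a common constant.

Let $\P_0$ be the law of the complex Gaussian field $\phi$ with covariance $G=(1-\Delta)^{-1}$. For $w$ of positive type, define the Wick-ordered mass and interaction as in \cite{FKSS17},
\[
\mathcal M=\int{:}|\phi|^2{:}\,,\qquad W^\epsilon=\frac12\iint{:}|\phi(x)|^2{:}\;w^\epsilon(x-y)\;{:}|\phi(y)|^2{:}\,.
\]
For $\kappa\in\R$ define the probability measure
\begin{equation}\label{Peps}
\dd\P^\epsilon\propto\exp\Big(-W^\epsilon+\Big(\int w^\epsilon G+1-\kappa\Big)\mathcal M\Big)\dd\P_0 .
\end{equation}
The density is bounded because $W^\epsilon\ge\frac12\hat w(0)\mathcal M^2$. The $p$-particle correlation function of $\P^\epsilon$ is
\[
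\gamma^\epsilon_p(\mathbf x;\mathbf y)=\int\phi(x_1)\cdots\phi(x_p)\,\bar\phi(y_1)\cdots\bar\phi(y_p)\,\dd\P^\epsilon .
\]

\subsection{The quantum system}

Let $\nu$ be the inverse temperature. On the bosonic Fock space over $L^2(\Lambda)$ consider the form sum
\[
H=\bigoplus_{n\ge0}\Big(\nu\sum_{i=1}^n(-\Delta_i-\mu)+\nu^2\sum_{i<j}w(x_i-x_j)\Big).
\]
Since $\inf w>0$, the operator $\ee^{-H}$ is trace class for every $\mu\in\R$. In terms of the creation and annihilation operators, the quantum correlation functions are
\[
\gamma_{\nu,p}(\mathbf x;\mathbf y)=\nu^p\,\tr\big(a^*(y_1)\cdots a^*(y_p)\,a(x_1)\cdots a(x_p)\,\ee^{-H}\big)\big/\tr\ee^{-H}.
\]
We define the free Green function, the free density, and the two-body energy by
\[
G_\nu=\nu\sum_{T\in\nu\N^*}\ee^{-T}\psi_T,\qquad \varrho=G_\nu(0)\asymp\nu^{-1/2},\qquad g=\inf\operatorname{spec}\big(-2\nu^{-1}\Delta+w\big),
\]
where the last operator acts on $L^2(\Lambda)$. Our chemical potential is
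\begin{equation}\label{mu}
\mu=\hat w(0)\varrho+\int wG_\nu-2\big(\hat w(0)-g\big)\varrho-\kappa .
\end{equation}
The first two terms are the direct and exchange counterterms of Wick ordering.

\subsection{Results}

\begin{theorem}[Convergence for all $s<3$]\label{main}
Let $w$ be admissible and of positive type, and let $\kappa\in\R$, $p\in\N^*$, and $1\le q<3$.
\begin{enumerate}
\item[(i)] As $\epsilon\to0$, the measures $\P^\epsilon$ converge weakly on $H^{-1}(\Lambda)$ to a non-Gaussian probability measure $\P$. Moreover, $\gamma_p^\epsilon$ converges in $L^q(\Lambda^{2p})$ to the correlation function $\gamma_p$ of $\P$.
\item[(ii)] For the Bose gas with potential $w$ and chemical potential \eqref{mu},
\[
\lim_{\nu\to0}\|\gamma_{\nu,p}-\gamma_p\|_{L^q(\Lambda^{2p})}=0 .
\]
\end{enumerate}
\end{theorem}

The case $q=2$ is Hilbert--Schmidt convergence. The third term of \eqref{mu} plays the role of the replacement of the Born approximation by the scattering length in dilute gases \cite{LSSY}. It has the following size.

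\begin{proposition}\label{size}
Let $w\asymp|x|^{-s}$. If $s<8/3$ then $(\hat w(0)-g)\varrho\to0$. If $5/2<s<3$ then
\[
(\hat w(0)-g)\varrho\asymp\nu^{(8-3s)/(2s-4)} .
\]
\end{proposition}

\begin{remark}
The proof allows an error $o(1)$ in \eqref{mu}, so Wick ordering alone suffices for $s<8/3$. It also shows that one may replace $w$ by $w^\epsilon$ in (ii) and let $\epsilon,\nu\to0$ at any relative speed.
\end{remark}

\begin{remark}
The argument uses translation invariance and the lower bound in \eqref{adm}, and does not cover traps. The measures of \cite{Bri,OOT} are defined with other cutoffs and counterterms. We do not use those constructions, and we do not prove an identification with them.
\end{remark}

\subsection{Strategy of proof}

We write the Bose gas as a gas of repelling Brownian loops, following Ginibre \cite{Gin}; this representation was applied to the present limit in \cite{FKSS22}. All divergences come from short loops. We add the loops in order of decreasing duration $T=K^{-2}$, and normalize the partition function $Z$ by the first two terms of its Mayer series. Flow equations for Mayer series go back to Brydges and Kennedy \cite{BK}, but we do not sum the series.

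By repulsivity, the derivative of $\log Z$ is at most the expectation of a centred two-body observable. The kernel of this observable is pointwise smaller than the pair interaction by a power of $K$. Hence a large multiple of it can be absorbed in the interaction, and the gas stays repulsive. Jensen's inequality then bounds the derivative by $K^{-c}$ times the logarithm of the partition function of a slightly different gas. Starting from the trivial bound $\log Z\le CK^3$, finitely many iterations give $\log Z\le C$. Perturbed Gibbs states are also used, in a different way, in \cite{LNR21}.

This bound lets us discard the loops shorter than a fixed $\delta$, uniformly in $\nu$. The limit $\nu\to0$ then involves only finitely many paths. For the self-interaction of a path we combine Varadhan's renormalization \cite{Sym}, in its dyadic form, with the local lemma \cite{EL,BS}, which handles the rare hard collisions. We identify the limit by applying the theorem of \cite{LNR21} to the smooth potentials $w^\epsilon$.

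\subsection{Organization of the paper}

Section \ref{s2} contains the loop representation and the estimates on one and two paths. Section \ref{s3} analyses the flow. In Section \ref{s4} we prove that the quantum correlation functions converge, and in Section \ref{s5} we identify their limit. Appendix \ref{app} contains the local lemma.

\section{The quantum problem}\label{s2}

In Sections \ref{s2}--\ref{s4}, $w$ is any admissible potential, and all estimates are uniform in $\epsilon_w$. We set
\[
\beta=\min\{3-\bar s,\tfrac14\},\qquad\sigma=\tfrac{3-\beta}2\in(1,\tfrac32),\qquad w_*=(2C_0)^{-1}\av{\cdot}^{-r}.
\]
Thus $c\le w_*\le w/2$ and $w\le C|x|^{\beta-3}$.

\subsection{Preparations}

A \emph{path} is a continuous map $\omega:[0,T]\to\Lambda$ with duration $T=T(\omega)=N\nu\in\nu\N^*$. Its \emph{legs} are $\omega_a(t)=\omega(a\nu+t)$, where $0\le t\le\nu$ and $0\le a<N$. For a potential $U$, legs $\eta,\eta'$, and paths $\omega,\omega'$, put
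\[
v_U(\eta,\eta')=\nu\int_0^\nu U(\eta(t)-\eta'(t))\,\dd t,\quad
v_U(\omega,\omega')=\sum_{a,b}v_U(\omega_a,\omega_b'),\quad
u_U(\omega)=\sum_{a<b}v_U(\omega_a,\omega_b).
\]
We write $v,u$ for $U=w$ and $v_*,u_*$ for $U=w_*$. We also set
\[
f=1-\ee^{-v},\qquad\cB(\omega)=T(\omega)+u_*(\omega).
\]
Note that $v_*(\omega,\omega')\ge cT(\omega)T(\omega')$ and $T^2\le C\cB$. If $n$ is a translation-invariant measure on paths, then
\begin{equation}\label{transl}
\int v_U(\omega',\omega)\,n(\dd\omega)=\hat U(0)\,T(\omega')\int T\,\dd n .
\end{equation}

Let $\W^T_{x,y}$ be the Brownian bridge measure of mass $\psi_T(x-y)$. The measures on open paths and on loops are
\[
\mathbb O_{x,y}=\nu\sum_{T\in\nu\N^*}\W^T_{x,y},\qquad \mathbb L=\sum_{T\in\nu\N^*}\frac\nu T\int\dd x\,\W^T_{x,x}.
\]
The Feynman--Kac formula and the cycle decomposition of permutations give Ginibre's representation \cite{Gin}: $\gamma_{\nu,p}(\mathbf x;\mathbf y)=\sum_{\pi\in S_p}\cZ_p(\mathbf x,\pi\mathbf y)/\cZ_0$, where
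\begin{equation}\label{ginibre}
\cZ_p(\mathbf x,\mathbf y)=\sum_{n\ge0}\frac1{n!}\int\prod_{i=1}^p\mathbb O_{x_i,y_i}(\dd\omega_i)\prod_{i=p+1}^{p+n}\mathbb L(\dd\omega_i)\;
\ee^{\sum_i(\mu T-u)(\omega_i)-\sum_{i<j}v(\omega_i,\omega_j)} .
\end{equation}
It extends from bounded potentials to $w$ by monotone approximation. Configurations with an infinite interaction have weight zero, and we disregard them.

\subsection{The two-body problem}

Let $\varphi\ge0$ be the ground state, normalized by $\int\varphi=1$:
\[
-2\Delta\varphi+\nu w\varphi=\nu g\varphi,\qquad g=\int w\varphi\le\hat w(0).
\]
Since $\varphi\le\ee^{\nu g}\ee^{2\Delta}\varphi$, we have $\varphi\le C$. From $1-\varphi=\frac\nu2(-\Delta)^{-1}((w-g)\varphi)$ we get
\begin{equation}\label{phi}
|1-\varphi|\le C\min\{1,\nu|x|^{\beta-1}\},\qquad|\nabla\varphi|\le C\nu|x|^{\beta-2},\qquad
\hat w(0)-g=\int w(1-\varphi)\le C\nu^{\beta/2}.
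\end{equation}
For the last bound, split the integral at $|x|=\sqrt\nu$.

\begin{proof}[Proof of Proposition \ref{size}]
Let $s>5/2$ and $r_0=\nu^{1/(s-2)}$. As above, $|1-\varphi|\le C\min\{1,\nu|x|^{2-s}\}$, so that $\hat w(0)-g\le Cr_0^{3-s}$. This uses only $w\le C|x|^{-s}$, and hence also proves the first claim. For the lower bound, use the trial function $1-t(1-|x|/r_0)_+$. It gives $g\le\hat w(0)-(ct-Ct^2)r_0^{3-s}+Cr_0^3$, and we take $t$ to be a small constant.
\end{proof}

Define
\[
J(t)=\int w\psi_t-(\hat w(0)-g)\psi_t(0),\qquad\theta=\nu\sum_{T\in\nu\N^*}\ee^{-T}J(T).
\]
Then $\mu=\theta+g\varrho-\kappa$. By \eqref{gauss} and \eqref{phi}, $|J(t)|\le C(1+t^{-\sigma})$ for $t\ge\nu$, and so $|\theta|\nu\le C\nu^{(1+\beta)/2}$. For a continuous function $X$ on $[0,\nu]$, set
\[
S(X)=\int\dd x\,\Big(1-\ee^{-\nu\int_0^\nu w(x+X_t)\dd t}\Big).
\]

\begin{lemma}\label{two}
\begin{enumerate}
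\item[(i)] Let $X$ be the difference of two independent processes on $[0,\nu]$, each of which is a Brownian motion or a Brownian bridge from $0$ to $0$ in $\R^3$. Then $\|S(X)-\nu^2g\|_{L^k}\le C_k\nu^{5/2+\beta}$ for all $k<\infty$.
\item[(ii)] For a Brownian motion $\omega$ and $1\le n\le1/\nu$, we have $|\E f(\omega_0,\omega_n)-\nu^2J(n\nu)|\le C\nu^{1+\beta}n^{-\sigma}$.
\end{enumerate}
\end{lemma}

\begin{proof}
All quantities in the statement are continuous in $w\in L^1$; for $g$ this follows from $\varphi\le C$. We may therefore assume that $w$ is smooth.

(i) Put $F_t(x)=1-\exp(-\nu\int_0^tw(x+X_{t'})\dd t')$. Apply It\^o's formula to $(1-F_t(x))\varphi(x+X_t)$ and integrate over $x$. With $H_t=\int F_t(x)\nabla\varphi(x+X_t)\,\dd x$, this gives
\[
S(X)-\nu^2g=\int F_\nu(x)\big(1-\varphi(x+X_\nu)\big)\dd x-\nu g\int_0^\nu\!\!\int F_t(x)\varphi(x+X_t)\,\dd x\,\dd t+\int_0^\nu H_t\cdot\dd X_t .
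\]
The second term is $O(\nu^4)$. By $1-\ee^{-y}\le y$ and \eqref{phi}, the first term and $H_t$ are bounded in absolute value by
\[
C\nu^2\int_0^\nu|X_\nu-X_{t'}|^{2\beta-1}\dd t'\qquad\text{and}\qquad C\nu^2\int_0^t|X_t-X_{t'}|^{2\beta-2}\dd t',
\]
respectively.

For $0<\chi<2$ we claim that $\|\int_0^t|X_t-X_{t'}|^{-\chi}\dd t'\|_{L^k}\le C_k\nu^{1-\chi/2}$. Indeed, $X_t-X_{t-\cdot}$ has the law of $X$ on $[0,t]$. Given the past up to $t_1$, the variance of $X_{t_2}$ is at least $c\min\{t_2-t_1,\nu-t_2\}$. The claim follows by expanding the $k$-th power, ordering the times, and applying \eqref{gauss} $k$ times.

Thus the first term is $O(\nu^{5/2+\beta})$ and $H_t=O(\nu^{2+\beta})$ in every $L^k$. The drift of $X$ is $O((\nu-t)^{-1/2})$ in every $L^k$. The Burkholder and H\"older inequalities now bound the last term by $C_k\nu^{5/2+\beta}$.

(ii) Put $l=n\nu$, $Y_t=\omega(l+t)-\omega(t)\in\R^3$, and $A_t=\nu\int_0^tw(Y_{t'})\dd t'$. The process $Y$ is stationary and reversible, so
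\[
\E f(\omega_0,\omega_n)=\nu^2\int w\psi_l-\nu\int_0^\nu\E\big[w(Y_0)(1-\ee^{-A_t})\big]\dd t .
\]
On $[0,l]$ each component of $Y$ has covariance $2(l-|t-t'|)$. Hence, given $Y_0$, it is there a bridge with generator $2\Delta$ from $Y_0$ to $-Y_0$ in time $2l$. Its drift is $\mathsf d_t=-(Y_0+Y_t)/(2l-t)$. It\^o's formula for $\ee^{-A_t}\varphi(Y_t)$ gives
\[
\big|\E[1-\ee^{-A_t}\mid Y_0]-(1-\varphi(Y_0))\big|\le\E\Big[|1-\varphi(Y_t)|+C\nu^2+\int_0^t|\nabla\varphi(Y_{t'})||\mathsf d_{t'}|\,\dd t'\Bigm|Y_0\Big].
\]
By \eqref{gauss}, \eqref{phi}, and H\"older's inequality with an exponent close to $1$,
\[
\E\,w(Y_0)|1-\varphi(Y_t)|\le Cl^{-\sigma}\nu t^{(\beta-1)/2},\qquad
\E\,w(Y_0)|\nabla\varphi(Y_t)||\mathsf d_t|\le Cl^{-\sigma-1/2}\nu t^{\beta/2-1}.
\]
So the errors contribute $O(\nu^{1+\beta}n^{-\sigma})$. The main term is $\nu^2\int w(1-\varphi)\psi_l$. We have $|\psi_l(y)-\psi_l(0)|\le Cl^{-3/2}\min\{1,|y|^2/l\}$. Therefore the main term differs from $\nu^2(\hat w(0)-g)\psi_l(0)$ by at most $C\nu^3l^{\beta-2}\le C\nu^{1+\beta}n^{-\sigma}$.
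\end{proof}

Summing (ii), we find for $T=N\nu\le1$ that
\begin{equation}\label{mean}
\sum_{a<b<N}\E f(\omega_a,\omega_b)-\theta T=\nu\sum_{l\in\nu\N^*}\big((T-l)_+-T\ee^{-l}\big)J(l)+O(T\nu^\beta)=O(T^{(1+\beta)/2}),
\end{equation}
because $|(T-l)_+-T\ee^{-l}|\le C\min\{l,T\}\ee^{-l}$.

\subsection{A single path I: free endpoint}

The \emph{skeleton} $\cS$ of a path consists of the increments of its legs, lifted to $\R^3$. Given $\cS$ and the starting point, the legs of a Brownian path are independent bridges.

\begin{lemma}\label{free}
Let $\omega$ be a Brownian motion of duration $T\le1$, and let $U\in\{w,w-w_*\}$. Then $D=\E[\ee^{\theta T-u_U}\mid\cS]$ satisfies
\[
\|D\|_{L^k}\le C_k\quad(k<\infty),\qquad\|D-1\|_{L^2}\le CT^{(1+\beta)/2}.
\]
\end{lemma}

\begin{proof}
For an \emph{edge} $e=\{a,b\}$ with $a<b$, put $n_e=b-a$, $f_e=1-\ee^{-v_U(\omega_a,\omega_b)}$, and $\bar f_e=\E[f_e\mid\cS]$. Given a second edge $e'=\{a',b'\}$ with $n_{e'}\ge n_e$, let $d$ be the length of $[a,b]\triangle[a',b']$. We claim that
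\begin{equation}\label{edges}
\E\bar f_e\bar f_{e'}+\mathbf 1_{e\ne e'}\E f_ef_{e'}\le C\nu^{1+\beta}\big(n_e(1+d)\big)^{-\sigma}.
\end{equation}
Each term is at most $\nu^2\iint\E[w(Y)w(Y')]\,\dd t\,\dd t'$, where $Y=\omega_b(t)-\omega_a(t)$ and $Y'=\omega_{b'}(t')-\omega_{a'}(t')$. For the first term, $Y'$ is built from a copy of $\omega$ that is independent given $\cS$. By \eqref{gauss}, the expectation is at most $C(\Var Y\cdot\Var(Y'|Y))^{-\sigma}$, where variances are per component. This expression is symmetric in $Y$ and $Y'$, and $\Var Y=2n_e\nu$.

If $d\ge8$, then $Y'$ contains the increments of at least $d/4$ legs on which $Y$ does not depend, and \eqref{edges} follows. If $d<8$, we use that each of $Y,Y'$ depends on a bridge on which the other does not. The product of variances is therefore at least $cn_e\nu\max\{t\wedge(\nu-t),\,t'\wedge(\nu-t')\}$. Since $\sigma<2$, integration again gives \eqref{edges}.

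Split the set of legs into two intervals, as equal as possible, and continue until only single legs remain. For an interval $I$ that gets split, let $|I|$ be its duration and $E_I$ the set of edges joining its two halves. Let $\Gamma_I$ be the quantity $\Gamma$ of Lemma \ref{LLL} for the edges inside $I$, conditionally on $\cS$. Put
\[
P_I=\sum_{e\in E_I}\bar f_e,\qquad\Gamma_I'=\Gamma_I+\sum_{e\ne e'\in E_I}\E[f_ef_{e'}\mid\cS],
\]
so that $P_I^2\le\Gamma_I'$. Given $e$ and $d$, there are $O(1)$ edges $e'$ that meet $e$. Within $E_I$ there are at most $n$ edges with $n_e=n$, and $O(1+d)$ edges $e'$ for given $e$ and $d$. Hence \eqref{edges} yields
\begin{equation}\label{Gamma}
\E\Gamma_I\le C|I|\nu^\beta,\qquad\E\Gamma'_I\le C|I|^{1+\beta}.
\end{equation}

In the notation of Lemma \ref{LLL}, applied conditionally on $\cS$, let $q_I=\E_{\mathcal A}[1-\prod_{e\in E_I}(1-f_e)]\in[0,1]$. Here $\mathcal A$ consists of the edges lying within one of the halves of $I$. Then
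\[
D=\ee^{\theta T}\prod_I(1-q_I).
\]
We have $|q_I-P_I|\le C\Gamma'_I$. If $\Gamma_I\le2^{-8}$, this follows from Lemma \ref{LLL} and Bonferroni's inequalities. Otherwise it follows from $|q_I-P_I|\le2+P_I^2$. Consequently $q_I^2\le C\Gamma_I'$ as well.

Let $X=\theta T-\sum_Iq_I$ and $\vartheta=T^{(1+\beta)/2}$. By \eqref{mean}, \eqref{Gamma}, and $\E u_*\le CT$, we have $|\E X|\le C\vartheta$. The $q_I$ of the $j$-th generation are independent and satisfy $\sum\E q_I^2\le C\vartheta^22^{-j\beta}$. Thus $\|X\|_{L^2}\le C\vartheta$.

A nonnegative variable $q$ satisfies $\E\ee^{-k(q-\E q)}\le\ee^{k^2\E q^2/2}$ for $k\ge0$. H\"older's inequality over the generations then gives $\E\ee^{kX}\le\ee^{Ck\vartheta+Ck^2\vartheta^2}$ for all $k\ge0$. Finally, $\ee^{-q}(1-q^2)\le1-q\le\ee^{-q}$ implies
\[
D\le\ee^X,\qquad(1-D)_+\le|X|+\min\Big\{1,\sum_Iq_I^2\Big\}.
\]
Both claims follow.
\end{proof}

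\subsection{A single path II: bridges}

Define $\widehat\W^T_{x,y}=\ee^{\theta T-u}\W^T_{x,y}$ and $\overline\W^T_{x,y}=\ee^{u_*}\widehat\W^T_{x,y}$. The second measure corresponds to the potential $w-w_*\ge w/2$, so it is also self-repelling.

\begin{lemma}\label{bridge}
\begin{enumerate}
\item[(i)] $|\overline\W^T_{x,y}|\le C\ee^{-cT^2}\psi_{2T}(x-y)$.
\item[(ii)] Mark at most four legs. Their joint law under $\overline\W^T_{x,y}$ is at most $C$ times the measure in which marked legs have their Wiener weight and each gap of duration $l$ has the weight $\psi_{2l}$. Hence the law of the positions at up to four given times is at most $C$ times their law under the bridge measure with generator $2\Delta$. The same holds if the path is cut into a bounded number of pieces and the interaction between the pieces is omitted.
\item[(iii)] For $T\le1$ we have $|\widehat\W^T_{x,x}|=\psi_T(0)\big(1+O(T^{(1+\beta)/2})\big)$.
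\end{enumerate}
\end{lemma}

\begin{proof}
The case $T=\nu$ follows from the bound on $\theta$. For $\nu<T\le1$, cut the path into halves and omit their mutual interaction. Conditioning on the skeleton leaves a product $D_1D_2$ of weights as in Lemma \ref{free}. Under $\W^T_{x,y}$, the increments of each half have a law bounded by $CT^{-3/2}$ times Wiener measure. By H\"older's inequality,
\[
\int D_1D_2\,\dd\W^T_{x,y}\le C\psi_T(x-y)^{1/2}T^{-3/4}\le C\psi_{2T}(x-y).
\]
For $T>1$, cut the path into $O(T)$ pieces of duration at most $1$. Their mutual interaction is at least $c(T^2-T)$. This proves (i).

For (ii), omit all interactions that involve a marked leg or join different gaps. Then apply (i) to each gap and use $\psi_t\le C\psi_{2t}$.

For (iii), Lemma \ref{free} and the Cauchy--Schwarz inequality give the claimed asymptotics for $\int D_1D_2\,\dd\W^T_{x,x}$. By (ii), the omitted interaction changes the mass by at most
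\[
CT^{-3/2}\nu^2\sum_{a,b}(\nu\operatorname{dist}(a,b))^{-\sigma}\le CT^{-3/2}\,T^{(1+\beta)/2}.
\]
Here $a$ and $b$ lie in different halves and the distance is cyclic.
\end{proof}

\subsection{The short loops}

We shall use two pairs of exponents, $(\chi,r')=(2\bar s-3,r)$ and $(\chi,r')=(\bar s-1,r/2)$. Both satisfy $1<\chi<3$ and $\chi-1<r'$. Fix $\alpha<1/2$ and $0<c_0\le\beta/6$ such that $\chi-1+c_0\le2\alpha r'$ for both pairs. Then, for $0<l\le1$,
\begin{equation}\label{room}
(\av{z}+\sqrt l)^{-\chi}\le Cl^{(c_0-1)/2}(\av{z}+l^\alpha)^{-r'}.
\end{equation}

A leg $\eta$ is \emph{good} if its lift satisfies $|\eta(t)-\eta(t')|\le|t-t'|^\alpha$ for all $t,t'$, and if
\[
\E_{\eta'}|S(\eta-\eta')-\nu^2g|\le\nu^{(5+\beta)/2}
\]
both for a Brownian motion $\eta'$ and for a bridge $\eta'$ from $0$ to $0$. A path is good if all its legs are. The $\alpha$-H\"older seminorm of a Brownian motion or such a bridge on $[0,\nu]$ is $O(\nu^{1/2-\alpha})$ in every $L^k$. Closed legs that wind around $\Lambda$ have mass $O(\nu^\infty)$. Hence Lemma \ref{two}(i) and Markov's inequality give
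\begin{equation}\label{bad}
\int\dd y\,\W^\nu_{x,y}(\text{bad})+\W^\nu_{x,x}(\text{bad})=O(\nu^\infty).
\end{equation}

Let $\delta_0\le1$ and $|\lambda|\le1/\delta_0$; both are chosen later. Define the translation-invariant measures
\[
\dot m_T=\mathbf 1_{\rm good}\,\ee^{\lambda T}\int\dd x\,\widehat\W^T_{x,x},\qquad m=\sum_{T\in\nu\N^*,\,T\le\delta_0}\frac\nu T\,\dot m_T .
\]
Until $\delta_0$ is fixed in Section \ref{s4}, constants do not depend on $\delta_0$ or $\lambda$.

\begin{proposition}\label{loops}
Let $T=K^{-2}\le\delta_0$, and let $\omega',\omega''$ be good paths. Then
\begin{gather}
\int\cB^j\ee^{\cB}\dd\dot m_T\le CK^{3-2j}\quad(j=0,1,2),\qquad|\dot m_T|=\ee^{\lambda T}\psi_T(0)\big(1+O(K^{-1-\beta})\big),\label{La}\\
\int v(\omega',\omega)v(\omega,\omega'')\,\ee^{\cB(\omega)}\dot m_T(\dd\omega)\le CK^{-c_0}v_*(\omega',\omega''),\label{Lb}\\
\int(v_*v)(\omega',\omega)\,m(\dd\omega)\le C\cB(\omega'),\qquad\iint v_*v\,\dd m\,\dd m\le C,\label{Lc}\\
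\Big|\int f(\omega',\omega)\,\dot m_T(\dd\omega)-g\,T|\dot m_T|\,T(\omega')\Big|\le CK^{-c_0}\cB(\omega').\label{Ld}
\end{gather}
\end{proposition}

\begin{proof}
The case $j=0$ and the formula for $|\dot m_T|$ follow from Lemma \ref{bridge} and \eqref{bad}. Next, let $U=\av{\cdot}^{-r'}$. We claim that
\begin{equation}\label{usq}
\int u_U^2\,\ee^{\cB}\dd\dot m_T\le CK^3T^{4-r'}.
\end{equation}
By Lemma \ref{bridge}(ii), it suffices to prove this for a Brownian loop. Cover the time circle by four equally spaced arcs of length $3T/4$. Any two times lie in a common arc, and on each arc the law is at most $CK^3$ times Wiener measure. For Brownian increments $Y_t=\omega(t+l)-\omega(t)$, \eqref{gauss} gives
\[
\E\,U(Y_t)U(Y_{t'})\le C\big(l\min\{l,|t-t'|\}\big)^{-r'/2}.
\]
So $\int_0^TU(Y_t)\dd t$ has $L^2$ norm at most $CTl^{-r'/2}$. Summing over $l\in\nu\N^*\cap(0,T)$ with weight $\nu$ proves \eqref{usq}. Together with the Cauchy--Schwarz inequality, this completes the proof of \eqref{La}.

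Let $U_1=w$ for the first pair of exponents and $U_1=w_*$ for the second. In both cases $U_1*w\le C\av{\cdot}^{-\chi}$. By Lemma \ref{bridge}(ii), the positions of a loop at two times at cyclic distance $l$ have density at most $CK^3\psi_{2l}(x_1-x_2)$. Hence, for good legs $\eta,\eta'$,
\begin{equation}\label{twopoint}
\int\sum_{b,b'}v_{U_1}(\eta,\omega_b)\,v(\eta',\omega_{b'})\,\ee^{\cB}\dd\dot m_T\le C\nu K\int_0^\nu\!\!\int_0^\nu\sum_l\big(\av{\eta(t)-\eta'(t')}+\sqrt l\big)^{-\chi}\dd t\,\dd t'.
\end{equation}
Here $l$ ranges over $(\pm(t-t')+\nu\mathbb Z)\cap(0,T)$. The value $l=|t-t'|$ arises only from $b=b'$. We bound \eqref{twopoint} in two ways.

(a) It is at most $CK^{-c_0}v_U(\eta,\eta')$. For $l\ge|t-t'|$, goodness and \eqref{room} bound the summand by $Cl^{(c_0-1)/2}U(\eta(t)-\eta'(t))$, and $\int\dd t'\sum_ll^{(c_0-1)/2}\le CK^{-1-c_0}$. The only other value is $l=\nu-|t-t'|$. There we compare with $l=\nu$ and bound the summand by
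\[
C(\nu/l)^{\chi/2}\,\nu^{(c_0-1)/2}\min_{t''}U(\eta(t'')-\eta'(t'')).
\]
Then we use $\iint(\nu/l)^{\chi/2}\dd t\,\dd t'\le C\nu^2$ and $\nu\le K^{-2}$.

(b) It is at most $CK^{-c_0}\nu^{2-r'/2}$, provided that the terms $b=b'$ are omitted in the case of the first pair. Indeed, bound the summand by $l^{-\chi/2}$, and note that $\chi<2$ for the second pair. The double integral is then at most $C\nu^{2-\chi/2}(T/\nu)^{(1+c_0)/2}$.

Summing (a) over legs gives \eqref{Lb}. For the second pair, use (a) for distinct legs of $\omega'$ and (b) for equal legs. This gives
\[
\int(v_*v)(\omega',\omega)\,m(\dd\omega)\le Cu_{\av{\cdot}^{-r/2}}(\omega')+C\nu^{1-r/4}T(\omega').
\]
The right-hand side is at most $C\cB(\omega')$. Its $m$-integral is bounded, by \eqref{usq}, $\int T\,\dd m\le C\nu^{-1/2}$, and $r<2$. This proves \eqref{Lc}.

Finally, Bonferroni's inequalities give
\[
0\le\sum_{a,b}f(\omega'_a,\omega_b)-f(\omega',\omega)\le\sum_{(a,b)\ne(a',b')}v(\omega'_a,\omega_b)\,v(\omega'_{a'},\omega_{b'}).
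\]
By (a) and (b), the $\dot m_T$-integral of the right-hand side is at most $CK^{-c_0}\cB(\omega')$. Up to translation, the law of $\omega_b$ under $\dot m_T$ is at most $CK^3$ times that of a Brownian motion if $T>\nu$, and of a bridge from $0$ to $0$ if $T=\nu$. By translation invariance and the goodness of $\omega_a'$,
\[
\int f(\omega'_a,\omega_b)\,\dd\dot m_T=\int S(\omega'_a-\omega_b)\,\dd\dot m_T=\nu^2g|\dot m_T|+O(K^3\nu^{(5+\beta)/2}).
\]
Summed over $a$ and $b$, the error is $O(K^{-\beta}T(\omega'))$. This proves \eqref{Ld}.
\end{proof}

\section{The flow in the duration of the loops}\label{s3}

\subsection{Normalized partition functions}

Let $T(t)$, $0\le t\le t_*$, run through $\nu\N^*\cap(0,\delta_0]$ in decreasing order, staying at the value $T$ for a time $\nu/T$. Put
\[
K=K(t)=T(t)^{-1/2},\qquad \dot m=\dot m_{T(t)},\qquad m_t=\int_0^t\dot m_{T(t')}\,\dd t'.
\]
Then $m_0=0$ and $m_{t_*}=m$. For $n>0$ we have
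\begin{equation}\label{scales}
\int_0^tK^n\le C_nK(t)^n,\qquad\int_t^{t_*}K^{-n}\le C_nK(t)^{-n}.
\end{equation}
Throughout this section $\delta_0$ is sufficiently small, so that $K$ is large.

A \emph{model of size} $\rho\le1/2$ is a pair $M=(V,b)$, consisting of a symmetric function of two good paths and a function of one good path, such that
\[
|V-v|\le\rho v_*,\qquad|b|\le\rho\cB .
\]
Then $\frac32v_*\le V\le2v$. Write $F=1-\ee^{-V}$, $F_\omega=F(\omega,\cdot)$, and $Fm_t(\omega)=\int F_\omega\dd m_t$. Let $\xi$ be a finite family of good paths, which we call \emph{tagged}. Define
\begin{equation}\label{Z}
Z_t(M,\xi)=\ee^{-\int\ee^b\dd m_t-\frac12\iint F\dd m_t\dd m_t}\sum_{n\ge0}\frac1{n!}\int\dd m_t^{\otimes n}\;\ee^{\sum_i(b+Fm_t)(\omega_i)-\sum_{i<j}V(\omega_i,\omega_j)}.
\end{equation}
Here $(\omega_i)$ consists of the tagged paths and the $n$ integrated loops. We write $\av{\cdot}_t$ for the corresponding normalized expectation, and set
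\[
\cN=1+\sum_i\cB(\xi_i),\qquad v_*(\xi)=\sum_{i<j}v_*(\xi_i,\xi_j).
\]

For a function $h$ and a symmetric kernel $k$, define the centred sums
\[
\cI_1(h)=\sum_ih(\omega_i)-\int h\,\dd m_t,\qquad
\cI_2(k)=\sum_{i\ne j}k(\omega_i,\omega_j)-2\sum_ikm_t(\omega_i)+\iint k\,\dd m_t\dd m_t .
\]
An \emph{observable} is an expression $\mathcal O=\frac12\cI_2(k)+\cI_1(h)+h_0$ with $h_0\in\R$. Its norm is
\[
\|\mathcal O\|=\max\big\{\sup|k|/v_*,\ \sup|h|/\cB,\ |h_0|\big\}.
\]
The next lemma shows that a small observable can be absorbed in the model.

\begin{lemma}\label{tilt}
There is a constant $C_1\ge1$ with the following property. If $M$ has size $\rho$ and $\rho'=\rho+C_1\|\mathcal O\|\le1/2$, then there is a model $M'$ of size $\rho'$ such that
\[
Z_t(M,\xi)\,\av{\ee^{\mathcal O}}_t\le\ee\,Z_t(M',\xi).
\]
\end{lemma}

\begin{proof}
Put $V'=V-k$, $F'=1-\ee^{-V'}$, $R=F-F'-k$, and $b'=b+h+Rm_t$. The mean value theorem gives $|R|\le2\|\mathcal O\|v_*v$. By \eqref{Lc}, $M'=(V',b')$ has the required size. Since $b'+F'm_t=b+Fm_t+h-km_t$, the definition \eqref{Z} gives
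\[
\log\frac{Z_t(M,\xi)\av{\ee^{\mathcal O}}_t}{Z_t(M',\xi)}=h_0+\frac12\iint R\,\dd m_t\dd m_t+\int\big(\ee^{b'}-\ee^b-b'+b\big)\dd m_t .
\]
The last integrand is $O(\|\mathcal O\|\cB^2\ee^{\cB})$. By \eqref{La} and \eqref{Lc}, the right-hand side is at most $C\|\mathcal O\|$, which is at most $1$ if $C_1$ is large.
\end{proof}

\subsection{The flow I: the derivative}

Differentiating \eqref{Z} gives
\begin{equation}\label{flow}
\partial_t\log Z_t=\int\dot m(\dd\omega)\,\big\langle\ee^{b(\omega)}(X_\omega-1)+\cI_1(F_\omega)\big\rangle_t,\qquad
X_\omega=\ee^{Fm_t(\omega)}\prod_i\big(1-F(\omega,\omega_i)\big).
\end{equation}
We bound $X_\omega$ by quadratic expressions. Fix a loop $\omega$ of duration $K^{-2}$, and put
\[
\vartheta=K^{-1-c_0},\qquad\zeta=K^{-1+c_0/2},\qquad a=Fm_t(\omega).
\]
We separate hard and soft collisions by setting
\[
h=F_\omega\mathbf 1_{F_\omega>\vartheta},\qquad\ell=-\log(1-F_\omega)\,\mathbf 1_{F_\omega\le\vartheta}.
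\]
Then $h\ell=0$, $\ell\le2\vartheta$, and
\begin{equation}\label{hard}
a+\int\ell\,\ee^{\cB}\dd m_t\le\frac CK,\qquad\int h\,\ee^{\cB}\dd m_t\le C\vartheta .
\end{equation}
The first bound follows from \eqref{transl} and $\int T\ee^{\cB}\dd m_t\le CK$. For the second, let $U=w\mathbf 1_{|x|\le K^{-1/6}}$. On the support of $m_t$ we have $v(\omega,\cdot)\le v_U(\omega,\cdot)+CK^{-3/2}$. Since $h\ne0$ implies $v(\omega,\cdot)>\vartheta/2$, we get $h\le4v_U(\omega,\cdot)$ there. Now use \eqref{transl} and $\hat U(0)\le CK^{-\beta/6}$.

Let $H_j$ be the $j$-th elementary symmetric function of the numbers $h(\omega_i)$. Put $L=\sum_i\ell(\omega_i)$, $y=L-a$, and
\begin{align*}
Q_\pm&=(1+a)(1-H_1+H_2)-(1-H_1)L+(\tfrac12\pm\zeta)y^2,\\
\mathcal R_\omega&=2H_3+H_2L+H_1y^2+y^4/\zeta .
\end{align*}

\begin{lemma}\label{deriv}
For every model of size $1/2$ there are observables $\mathcal O_\pm$ with $\|\mathcal O_\pm\|\le CK^{-c_0/2}$ such that
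\[
\av{\mathcal O_-}_t-\int\av{\mathcal R_\omega}_t\,\ee^{b(\omega)}\dot m(\dd\omega)\le\partial_t\log Z_t\le\av{\mathcal O_+}_t .
\]
\end{lemma}

\begin{proof}
Let $P=\prod_i(1-h(\omega_i))$ and $\Phi(y)=\ee^{-y}-1+y\ge0$. Then
\[
X_\omega=P\ee^{-y}=(1+a)P-PL+P\Phi(y).
\]
Since $y\ge-a$, we have $(\frac12-\zeta)y^2-y^4/\zeta\le\Phi(y)\le(\frac12+\zeta)y^2$. Bonferroni's inequalities for $P$ now give
\[
Q_--\mathcal R_\omega\le X_\omega\le Q_+ .
\]

Next we write $Q_\pm=\frac12\cI_2(k_2)+\cI_1(k_1)+k_0$. Put $a_h=\int h\,\dd m_t$, $a_\ell=\int\ell\,\dd m_t$, and $d=\frac12\int\ell^2\dd m_t$. By \eqref{hard} and Taylor expansion,
\[
a_h=O(\vartheta),\qquad d=O(\vartheta/K),\qquad a-a_h-a_\ell+d=O(\vartheta^2/K).
\]
Using $h\ell=0$, we compute
\begin{align*}
k_2&=(1+a)\,h\otimes h+h\otimes\ell+\ell\otimes h+(1\pm2\zeta)\,\ell\otimes\ell,\\
k_1&=\big(a_\ell-(1+a)(1-a_h)\big)h-(1-a_h)\ell+(1\pm2\zeta)\big((a_\ell-a)\ell+\tfrac12\ell^2\big),\\
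k_0&=1+(a-a_h-a_\ell+d)+\tfrac12(a_h+a_\ell-a)^2+\tfrac12aa_h^2\pm\zeta\big((a_\ell-a)^2+2d\big).
\end{align*}
Therefore
\[
|k_2|\le CF_\omega\otimes F_\omega,\qquad|k_1+F_\omega|\le C\vartheta F_\omega,\qquad|k_0-1|\le C\zeta\vartheta/K=CK^{-3-c_0/2}.
\]
In view of \eqref{flow}, we take
\[
\mathcal O_\pm=\int\dot m(\dd\omega)\Big(\ee^{b(\omega)}\big(Q_\pm-1+\cI_1(F_\omega)\big)-(\ee^{b(\omega)}-1)\,\cI_1(F_\omega)\Big).
\]
The two-body kernel is $O(K^{-c_0}v_*)$ by \eqref{Lb}. The one-body kernel at $\omega'$ is $O((\vartheta K+K^{-1})T(\omega'))$, by \eqref{transl}, \eqref{La}, and $|\ee^b-1|\le\cB\ee^{\cB}$. The constant is $O(K^{-c_0/2})$ by \eqref{La}.
\end{proof}

\subsection{The flow II: upper bound}

\begin{proposition}\label{upper}
For every model $M$ of size $1/4$, every $t$, and every $\xi$,
\[
Z_t(M,\xi)\le\exp\big(\cN/2-v_*(\xi)\big).
\]
\end{proposition}

\begin{proof}
Put $Y_M(t)=\log Z_t(M,\xi)+v_*(\xi)$. We begin with a crude bound for models of size $1/2$. Write $T_i=T(\omega_i)$. After adding $v_*(\xi)$, the exponent in the integrand of \eqref{Z} is at most
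\[
\sum_i\big(\tfrac12\cB(\omega_i)+CKT_i\big)-c\sum_{i<j}T_iT_j\le CK^2+\sum_i\big(\tfrac12\cB(\omega_i)+CT_i^2\big).
\]
The prefactor in \eqref{Z} is at most $1$, the integrated loops have $T_i\le1$, and $\int\ee^{\cB}\dd m_t\le CK^3$. Hence $Y_M(t)\le C\cN K^3$.

Now let $c_1=c_0/4$ and let $M$ have size $\rho<0.4$. By Lemma \ref{deriv}, Jensen's inequality, and Lemma \ref{tilt},
\begin{equation}\label{improve}
\partial_tY_M\le K^{-c_1}\log\big\langle\exp(K^{c_1}\mathcal O_+)\big\rangle_t\le K^{-c_1}\big(1+Y_{M'}(t)-Y_M(t)\big).
\end{equation}
The model $M'$ depends on $t$ and has size $\rho'=\rho+C\delta_0^{c_1/2}$.

Suppose that $Y_{M'}(t)\le C\cN K^n$ for all $t$ and all models of size $\rho'$, where $n>0$. We have $Y_M(0)\le\rho\cN$. Using \eqref{improve} at the times when $Y_M\ge0$, we find
\[
Y_M(t)\le\rho\cN+C\cN\int_0^tK^{n-c_1}.
\]
If $n>c_1$, then by \eqref{scales} the exponent $n$ has been lowered to $n-c_1$.

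Start from $n=(j+\frac12)c_1\ge3$, with a fixed integer $j$. After $j$ steps the exponent is $c_1/2$. One more step gives $Y_M\le(\frac14+C\delta_0^{c_1/4})\cN$ for models of size $1/4$. If $\delta_0$ is small, all sizes used are below $0.4$ and the last bound is at most $\cN/2$.
\end{proof}

\subsection{The flow III: convergence}

\begin{proposition}\label{conv}
Let $M=(V,b)$ and $M'=(V,b')$ have size $1/8$, and let $\xi$ consist of $n$ paths. Then
\[
|\partial_tZ_t(M,\xi)|\le C2^nK^{-c_0/2}\ee^{\cN},\qquad
|Z_t(M,\xi)-Z_t(M',\xi)|\le C\ee^{\cN}\sup\frac{|b-b'|}{\cB}.
\]
\end{proposition}

\begin{proof}
Apply Lemma \ref{tilt} and Proposition \ref{upper} to $\pm\mathcal O/(8C_1\|\mathcal O\|)$, and use $|x|\le\ee^x+\ee^{-x}$. For every observable $\mathcal O$ this gives
\begin{equation}\label{obs}
Z_t\,\av{|\mathcal O|}_t\le C\|\mathcal O\|\ee^{\cN/2}.
\end{equation}
The derivative of $Z_t$ with respect to $b$ in a direction $b_1$ is $Z_t\av{\cI_1(b_1)}_t-Z_t\int(\ee^b-1)b_1\,\dd m_t$. So the second claim follows from \eqref{obs} and \eqref{La}.

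For the first claim, by Lemma \ref{deriv} and \eqref{obs} it remains to estimate $\mathcal R_\omega$. By \eqref{Z}, for a sum over $j$ distinct untagged loops,
\[
Z_t(M,\xi)\Big\langle\sum A(\omega_{i_1},\dots,\omega_{i_j})\Big\rangle_t=\int A(\boldsymbol\omega)\,Z_t(M,\xi\cup\boldsymbol\omega)\,m_t^{\otimes j}(\dd\boldsymbol\omega).
\]
For $A\ge0$, Proposition \ref{upper} bounds this by $\ee^{\cN/2-v_*(\xi)}\int A\,\dd(\ee^{\cB}m_t)^{\otimes j}$.

Use $y^2\le L^2+a^2$ and $y^4\le L^4+a^4$, and expand $\mathcal R_\omega$ into sums over distinct paths. Each term is either a product of three factors $h,\ell,a$ containing at least one $h$, or $\zeta^{-1}$ times a product of four factors $\ell,a$. By \eqref{hard} and $\ell\le2\vartheta$, every factor other than the first occurrence of a tagged path contributes $O(1/K)$. If that factor is an $h$, it contributes $O(\vartheta)$. Apart from the prefactor $\ee^{\cN/2-v_*(\xi)}$, we obtain the following bounds.
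\begin{itemize}
\item The terms with no tagged path give $C\vartheta K^{-2}+C\zeta^{-1}K^{-4}\le CK^{-3-c_0/2}$.
\item The terms with one tagged path give $CK^{-2}\sum_iF(\omega,\xi_i)$.
\item The remaining terms give $Cn^2\sum_{i<j}F(\omega,\xi_i)F(\omega,\xi_j)$, since $h\le1$ and $\ell\le2\vartheta$.
\end{itemize}
We integrate over $\omega$, using \eqref{La}, \eqref{transl}, and \eqref{Lb} respectively. The result is
\[
Z_t\int\av{\mathcal R_\omega}_t\,\ee^{b(\omega)}\dot m(\dd\omega)\le CK^{-c_0/2}\big(\cN+n^2v_*(\xi)\big)\ee^{\cN/2-v_*(\xi)}\le C2^nK^{-c_0/2}\ee^{\cN}.\qedhere
\]
\end{proof}

\section{The high-temperature limit}\label{s4}

\begin{proposition}\label{quantum}
Consider a sequence of triples $(\nu,w,\kappa)$ such that $\nu\to0$, $w$ converges in $L^1$, and $\kappa$ converges. Suppose that the potentials are admissible with the same $r,\bar s,C_0$, and let $\mu$ be given by \eqref{mu}. Then $\gamma_{\nu,p}$ converges in $L^q$ for all $q<3$. The limit $\gamma_p$ depends only on the limits of $w$ and $\kappa$, and
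\begin{equation}\label{moments}
\gamma_p\ge0,\qquad\int\gamma_p\le C^p\sqrt{p!},\qquad\int\gamma_1>0 .
\end{equation}
\end{proposition}

We prove this in the rest of the section. Once convergence is known for every sequence, independence of the sequence follows by interlacing.

\subsection{Choice of the model}

Let $\varrho_m=\int T\,\dd m$, and choose $\lambda$ so that
\[
\lambda+g\varrho_m=g\varrho-\kappa .
\]
The quantity $\varrho_m$ is continuous and increasing in $\lambda$. At $\lambda=0$ it differs from $\varrho$ by $O(\delta_0^{-1/2})$, by \eqref{La}. So there is a unique solution, and $|\lambda|\le C\delta_0^{-1/2}\le1/\delta_0$.

Put $b=g\varrho_mT-fm$ and $M=(v,b)$. By \eqref{Ld}, $M$ has size $C\delta_0^{c_0/2}$. By Proposition \ref{conv} and \eqref{scales},
\begin{equation}\label{lower}
Z_{t_*}(M,\emptyset)\ge1-C\delta_0^{c_0/4},\qquad Z_{t_*}(M,\{\omega\})\ge\ee^{-\cB(\omega)}-C\delta_0^{c_0/4}\ee^{\cB(\omega)}.
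\end{equation}
For $T\le\delta_0$ consider the measure $\mathbf 1_{\rm good}\int\dd y\,\widehat\W^T_{x,y}$. By Lemmas \ref{free} and \ref{bridge} and \eqref{bad}, its mass is at least $1/2$ and the integral of $\ee^{\cB}$ is at most $C$. By the Cauchy--Schwarz inequality, the integral of $\ee^{-\cB}$ is at least $c$.

We now fix $\delta_0$ so small that Section \ref{s3} applies, $M$ has size $1/16$, the first bound in \eqref{lower} is at least $1/2$, and the integral of the second bound against the above measure is at least $c/2$. From here on constants may depend on $\delta_0$.

Let $\widehat{\mathbb O}_{x,y}$ and $\widehat{\mathbb L}$ be the measures $\mathbb O_{x,y}$ and $\mathbf 1_{T>\delta_0}\mathbb L$, multiplied by $\mathbf 1_{\rm good}\ee^{(\theta+\lambda)T-u}$. Define
\begin{equation}\label{zp}
z_p(\mathbf x,\mathbf y)=\sum_{n\ge0}\frac1{n!}\int\prod_{i=1}^p\widehat{\mathbb O}_{x_i,y_i}(\dd\xi_i)\prod_{i=p+1}^{p+n}\widehat{\mathbb L}(\dd\xi_i)\;Z_{t_*}(M,\xi).
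\end{equation}
We have $(\theta+\lambda)T+b+fm=\mu T$. Hence the configurations of good paths contribute exactly $\mathcal Vz_p$ to \eqref{ginibre}, where $\mathcal V=\exp(\int\ee^b\dd m+\frac12\iint f\,\dd m\,\dd m)$. Proposition \ref{upper} and Lemma \ref{bridge}(i) give
\begin{equation}\label{dom}
z_0\ge\frac12,\qquad z_p(\mathbf x,\mathbf y)\le C^{p+1}\prod_{i=1}^p\big(|x_i-y_i|+\sqrt\nu\big)^{-1}.
\end{equation}
Our choice of $\delta_0$ gives $\int z_1\ge c$. Keeping the factor $\ee^{-v_*(\xi)}\le\exp(-c\sum_{i<j\le p}T_iT_j)$ in Proposition \ref{upper}, we also get, for $p\ge1$,
\[
p!\int z_p\le C^p\,p!\int_{\R_+^p}\ee^{-c(T_1+\dots+T_p)^2}\dd\mathbf T\le C^p\sqrt{p!}\,.
\]
Proposition \ref{quantum} therefore follows once we show that bad paths are negligible and that $z_p/z_0$ converges.

\subsection{Bad paths}

In \eqref{ginibre}, omit all interactions that involve a bad leg. Regard the maximal good segments of the bad paths as additional tagged paths. We integrate out the good loops of duration at most $\delta_0$ by Proposition \ref{upper}. The resulting bound is $C\mathcal V$ times a product of weights, one for each remaining path.

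By Lemma \ref{bridge}(i), a good segment summed over its duration has a kernel bounded by $C\nu^{-3/2}$. Let $\mathcal G$ be the identity plus the operator with this constant kernel. A bad leg has the translation-invariant kernel $B(x,y)=\ee^{\mu\nu}\W^\nu_{x,y}(\text{bad})\le C\nu^{-3/2}$. We root each bad loop at a bad leg. The total weights of a bad loop and of a bad open path are then at most
\[
\sum_{j\ge1}\int\dd x\,(B\mathcal G)^j(x,x)\qquad\text{and}\qquad\nu\sum_{j\ge1}\big(\mathcal G(B\mathcal G)^j\big)(x,y).
\]
By \eqref{bad}, the first is $O(\nu^\infty)$. The second is $O(\nu^\infty)$ in $L^1$ and $O(\nu^{-1/2})$ in $L^\infty$. Summing over the number of bad loops and interpolating, we obtain
\begin{equation}\label{nobad}
\|\cZ_p/\mathcal V-z_p\|_{L^q}=O(\nu^\infty)\qquad(p\ge0,\ q<\infty).
\end{equation}

\subsection{Removal of the short loops}

Let $\delta>0$ be small, and let $t$ be the time at which $m_t=\mathbf 1_{T>\delta}\,m$. Put
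\[
\varrho_\delta=\nu\sum_{T\le\delta}\ee^{-T}\psi_T(0),\qquad b_\delta=g(\varrho_m-\varrho_\delta)T-fm_t .
\]
By \eqref{La} and \eqref{Ld}, $|b-b_\delta|\le C\delta^c\cB$. Define $z_p^\delta$ by \eqref{zp}, with $Z_t((v,b_\delta),\xi)$ in place of $Z_{t_*}(M,\xi)$. Proposition \ref{conv} and Lemma \ref{bridge}(i) give, uniformly in $\nu$,
\begin{equation}\label{cut}
\|z_p-z_p^\delta\|_{L^1}\le C_p\delta^c .
\end{equation}
Moreover $z_p^\delta/z_0^\delta=\cZ_p^\delta/\cZ_0^\delta$. Here $\cZ^\delta_p$ is \eqref{ginibre} restricted to good paths and to loops longer than $\delta$, with $\mu$ replaced by $\theta+g(\varrho-\varrho_\delta)-\kappa$. Note that $\cZ_0^\delta\ge1$.

\subsection{Convergence at fixed cutoff}

\begin{lemma}\label{fixed}
For fixed $\delta$ and $p\ge0$, the function $\cZ_p^\delta$ converges in $L^1$.
\end{lemma}

\begin{proof}
Consider first the weight $D$ of Lemma \ref{free}, with $U=w$ and with durations $T\le1$ that converge to a positive limit. By scaling, we regard $D$ as a function of a Brownian motion on $[0,1]$. We claim that it converges in every $L^k$. By Lemma \ref{free}, convergence in probability suffices. Lemma \ref{LLL}(iii) and \eqref{Gamma} give
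\[
\log D=\Big(\theta T-\sum_I\E P_I\Big)-\sum_I(P_I-\E P_I)+o(1)
\]
in probability. The first term converges, by \eqref{mean} and dominated convergence. In the second, the generations beyond the $j$-th contribute $O(2^{-j\beta/2})$ in $L^2$.

It remains to treat a single $P_I$. For continuous $\tilde w\ge0$, each pair of legs satisfies $|f-v_{\tilde w}|\le v_{|w-\tilde w|}+v_{\tilde w}^2$. So replacing $f$ by $v_{\tilde w}$ changes $P_I$ by at most $C\|w-\tilde w\|_{L^1}+o(1)$ in $L^1$. After this replacement, $P_I$ converges to $\iint\tilde w(\omega(t)-\omega(t'))\,\dd t\,\dd t'$, with $t$ and $t'$ in the two halves of $I$. Taking $\tilde w$ close to the limit of $w$ proves the claim.

We turn to $\cZ_p^\delta$. The number $g(\varrho-\varrho_\delta)-\kappa$ converges. By Lemma \ref{bridge}(i) and dominated convergence, we may fix the number of loops and assume that all durations converge to positive limits. We must then prove convergence in $L^1(\dd\mathbf x\,\dd\mathbf y)$ of the integral of $\mathbf 1_{\rm good}\exp(-\sum_{i<j}v(\omega_i,\omega_j))$ against a product of measures $\widehat\W$, with the roots of the loops integrated out.

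Cut each path into a fixed number of pieces, at least two, whose durations are at most $1$ and have positive limits. In the interactions between different pieces, replace $w$ by $\tilde w$. This causes an error $O(\|w-\tilde w\|_{L^1})$ in $L^1$. For pieces of different paths this follows from \eqref{transl}. For pieces of the same path it follows from Lemma \ref{bridge}(ii), since $\nu^2\sum(\nu\operatorname{dist}(a,b))^{-3/2}\le C$ when $a$ and $b$ range over different pieces.

On good paths we may now replace each leg by its starting point in these interactions, with a uniform error $o(1)$. We then remove the restriction to good paths, by Lemma \ref{bridge}(ii) and \eqref{bad}. Conditioning on the skeletons leaves the product of the weights $D$ of the pieces and a bounded function. That function converges uniformly on compact sets of paths.

Under the bridge measures, the increments of each piece have a law bounded by a constant times Wiener measure. By the claim and H\"older's inequality, we may replace each $D$ by a fixed bounded continuous function of the rescaled piece, with an arbitrarily small error. The lemma now follows from the weak continuity of bridge measures in their duration.
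\end{proof}

By Lemma \ref{fixed} and \eqref{cut}, $z_p/z_0$ is a Cauchy sequence in $L^1$. By \eqref{dom} it converges in $L^q$ for $q<3$. Together with \eqref{nobad}, this proves Proposition \ref{quantum}.

\section{The classical problem}\label{s5}

\subsection{Smooth potentials}

We use the following result, which is the homogeneous case of the main theorem of \cite{LNR21}; see also \cite{FKSS22}.

\begin{theorem}[Lewin, Nam, and Rougerie]\label{LNR}
Let $U$ be smooth, even, and of positive type on $\Lambda$, and let $\kappa'>0$. Consider the Bose gas with potential $U$. There is a choice of chemical potential
\[
\mu=\hat U(0)\,\nu\tr\big(\ee^{\nu(\kappa'-\Delta)}-1\big)^{-1}-\kappa'+o(1)
\]
for which every $\gamma_{\nu,p}$ converges in Hilbert--Schmidt norm as $\nu\to0$. The limit is the correlation function of the measure proportional to $\ee^{-W'}\dd\P_0'$. Here $\P_0'$ is the Gaussian measure with covariance $(\kappa'-\Delta)^{-1}$, and $W'$ is the interaction with potential $U$ in which $|\phi|^2$ is Wick ordered with respect to $\P_0'$.
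\end{theorem}

We apply this with $U=w^\epsilon$. Let $d(\kappa')=\tr((\kappa'-\Delta)^{-1}-(1-\Delta)^{-1})$. We have $\dd\P_0'\propto\ee^{-(\kappa'-1)\mathcal M}\dd\P_0$, and the two Wick-ordered densities differ by the constant $d(\kappa')$. So the measure in Theorem \ref{LNR} is proportional to
\[
\exp\big(-W^\epsilon+(\hat w(0)d(\kappa')+1-\kappa')\mathcal M\big)\dd\P_0,
\]
and the chemical potential is $\hat w(0)\varrho+\hat w(0)d(\kappa')-\kappa'+o(1)$.

The map $\kappa'\mapsto\hat w(0)d(\kappa')-\kappa'$ is a decreasing bijection from $(0,\infty)$ to $\R$. Choose $\kappa'$ so that its value is $\int w^\epsilon G-\kappa$. Then the measure is $\P^\epsilon$. For the bounded potential $w^\epsilon$, \eqref{phi} gives $\hat w(0)-g=O(\nu)$, and $\int w^\epsilon G_\nu\to\int w^\epsilon G$. So the chemical potential is \eqref{mu} for $w^\epsilon$, with $\kappa$ replaced by $\kappa+o(1)$.

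\subsection{Proof of Theorem \ref{main}}

By Proposition \ref{quantum}, $\gamma_{\nu,p}$ converges in $L^q$ to a function $\gamma_p$. Let $\epsilon_j\to0$. For each $j$, the correlation functions of the gas just described converge to $\gamma_p^{\epsilon_j}$. By Proposition \ref{quantum}, they do so in $L^q$. Choose $\nu_j\le1/j$ so small that both the $L^q$ distance and the error in $\kappa$ are at most $1/j$. Since $w^{\epsilon_j}\to w$ in $L^1$, Proposition \ref{quantum} applied to this diagonal sequence gives $\gamma_p^{\epsilon_j}\to\gamma_p$ in $L^q$.

The measures $\P^\epsilon$ are tight on $H^{-1}$ as $\epsilon\to0$, because
\[
\int\|\phi\|_{H^{-7/8}}^2\,\dd\P^\epsilon\le\|\gamma_1^\epsilon\|_{L^2}\big(\tr(1-\Delta)^{-7/4}\big)^{1/2}\le C .
\]
Every limit point is invariant under $\phi\mapsto\ee^{\mathrm it}\phi$. By uniform integrability, its correlation functions are the $\gamma_p$. By \eqref{moments}, the $2p$-th absolute moment of $\int h\phi$ is at most $C^p\sqrt{p!}\,\|h\|_{L^\infty}^{2p}$ for smooth $h$. The moments therefore determine the limit point, and $\P^\epsilon$ converges to a measure $\P$.

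If $\P$ were Gaussian, we would have $\int\gamma_p=p!\,(\int\gamma_1)^p$. This contradicts \eqref{moments} for large $p$. \qed

\appendix

\section{The local lemma}\label{app}

The following lemma combines the induction of Erd\H os and Lov\'asz \cite{EL} with the argument of Boppana and Spencer \cite{BS}.

Consider independent random variables indexed by $a$, and a finite set of pairs $e=\{a,b\}$. For each pair let $f_e\in[0,1]$ be a function of the variables $a$ and $b$, and put $\bar f_e=\E f_e$. Define
\[
\Gamma_e=\sum_{e':\,e'\cap e\ne\emptyset}\big(\bar f_e\bar f_{e'}+\mathbf 1_{e\ne e'}\E f_ef_{e'}\big),\qquad\Gamma=\sum_e\Gamma_e .
\]
For a set $\mathcal A$ of pairs, let $\Pi_{\mathcal A}=\prod_{e\in\mathcal A}(1-f_e)$ and $\E_{\mathcal A}X=\E[X\Pi_{\mathcal A}]/\E\Pi_{\mathcal A}$.

\begin{lemma}\label{LLL}
Suppose that $\Gamma\le2^{-8}$.
\begin{enumerate}
\item[(i)] If $X\ge0$ depends on at most four variables, then $\E_{\mathcal A}X\le2\E X$.
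\item[(ii)] If $e\notin\mathcal A$, then $|\E_{\mathcal A}f_e-\bar f_e|\le4\Gamma_e$.
\item[(iii)] $|\log\E\prod_e(1-f_e)+\sum_e\bar f_e|\le C\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each $a$ we have $\sum_{e\ni a}\bar f_e\le\sqrt\Gamma\le1/16$. We prove (i) by induction on the size of $\mathcal A$. Let $\mathcal A'\subset\mathcal A$ consist of the pairs that involve none of the variables of $X$. Then $\E X\Pi_{\mathcal A}\le\E X\,\E\Pi_{\mathcal A'}$. Add the pairs of $\mathcal A\setminus\mathcal A'$ one at a time and use the induction hypothesis. This gives
\[
\frac{\E\Pi_{\mathcal A}}{\E\Pi_{\mathcal A'}}\ge1-2\sum_{e'\in\mathcal A\setminus\mathcal A'}\bar f_{e'}\ge\frac12,
\]
which proves (i).

For $X=f_e$, the same estimate gives the upper bound in (ii). For the lower bound, independence and (i) give
\[
\E_{\mathcal A}f_e\ge\E_{\mathcal A'}\Big[f_e\Big(1-\sum_{e'\in\mathcal A\setminus\mathcal A'}f_{e'}\Big)\Big]\ge\bar f_e-2\Gamma_e .
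\]
For (iii), order the pairs and let $\mathcal A_e$ be the set of pairs preceding $e$. The logarithm equals $\sum_e\log(1-\E_{\mathcal A_e}f_e)$. Now use (i), (ii), and $\bar f_e^2\le\Gamma_e$.
\end{proof}

\end{document}
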